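# Poisson statistics persist at the mobility edge for quantum particles in a random potential on random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the level statistics at the critical point of the Anderson transition on random regular graphs, for every degree at least three and for potentials with a Cauchy component. As predicted in the physics literature, the statistics are Poisson and the critical eigenfunctions are concentrated on sets of bounded size.

## I. Introduction

On regular trees, the regimes of localized and of extended states of a random Schrödinger operator are by now described by complementary criteria [6]. Random regular graphs are the finite counterparts of these trees, and on them the transition should be visible in the statistics of neighboring eigenvalues. This raises the question of which statistics occur at the transition itself. We answer it here.

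### A. Level statistics and the localization transition

Let $\mathcal G_N$ be a uniformly chosen simple $(K+1)$-regular graph on $N$ vertices, with $K\ge2$ fixed, and let
$$(H\psi)(x)=-\sum_{y\sim x}\psi(y)+V(x)\psi(x). \tag{1.1}$$
Denote the eigenvalues by $\lambda_k$ and the normalized eigenfunctions by $u_k$. The level statistics at an energy $E_N$ are those of the point process
$$\xi_N=\sum_k\delta_{N(\lambda_k-E_N)} .$$
The following points give the background.

1. On $\mathbb Z^d$, exponential decay of a fractional moment of the Green function implies Poisson statistics [3, 18]. Geisinger [12] proved Poisson statistics on large regular graphs at strong disorder. Truncated trees are dominated by their boundary and do not display the transition of the infinite tree [4].

2. At a mobility edge in finite dimension one expects a third kind of statistics, neither Poisson nor that of random matrices [20]. In infinite dimension, and in particular on random regular graphs, the critical point is instead predicted to behave like the localized phase, with Poisson statistics and inverse participation ratios of order one [19, 22, 23].

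3. Aggarwal and Lopatto [2], building on [6, 7], proved the existence of mobility edges on trees of large degree. Liu and Lopatto [14] carried that phase diagram over to random regular graphs. To our knowledge, the prediction in 2 has not been proved for any degree or potential.

4. The usual route to Poisson statistics is closed at the mobility edge. There the sum of $\mathbb E|G(0,x)|^s$ over the sphere $|x|=n$ of the tree grows exponentially for every $0<s<1$.

### B. Statement of the main result

We assume:

**A1.** The variables $V(x)$ are independent and identically distributed, and independent of the graph.

**A2.** $V=W+\beta\,\mathsf C$, where $\beta>0$, $\mathsf C$ is a standard Cauchy variable, and $W$ is bounded and independent of $\mathsf C$.

The density $\rho$ of $V$ then satisfies $\rho(v)\asymp(1+v^2)^{-1}$ and $|\rho'|\le C\rho$. The case $W=0$ is the Lloyd model [15].

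The phase boundary is given by the criterion of Abou-Chacra, Anderson and Thouless [1, 17]. Let $\Gamma^W(\cdot)$ be the Green function at the root of the $K$-ary tree with potential $W$. Let $\nu_E$ be the law of
$$\operatorname{Re}\Gamma^W(E+i\beta)+\mathsf C\operatorname{Im}\Gamma^W(E+i\beta).$$
Sums and reciprocals of independent Cauchy variables are Cauchy, so $\nu_E$ is a fixed point of the real recursion $\Gamma=(V-E-\sum_{j=1}^K\Gamma_j)^{-1}$. Put $\zeta=E+\Gamma_1+\dots+\Gamma_{K-1}$, with independent $\Gamma_j$ of law $\nu_E$, and define
$$(T_sF)(\sigma)=K\,\mathbb E\Big[|V-\sigma|^{-s}\,F\Big(\zeta+\frac1{V-\sigma}\Big)\Big],\qquad 0<s<2. \tag{1.2}$$
This operator acts on the functions $F$ for which $(1+\sigma^2)^{s/2}F(\sigma)$ is continuous on $\mathbb R\cup\{\infty\}$. Let $\Lambda(s;E)$ be its principal eigenvalue (Appendix A).

The function $\Lambda(1;\cdot)$ is continuous. On the infinite tree the spectrum is pure point where $\Lambda(1;E)<1$ and absolutely continuous where $\Lambda(1;E)>1$ (Appendix B). Every mobility edge therefore satisfies $\Lambda(1;E)=1$.

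The density of states of the $(K+1)$-regular tree is
$$\varrho(E)=\pi^{-1}\,\mathbb E\operatorname{Im}G^W(0,0;E+i\beta)>0,$$
where $G^W$ is its Green function with potential $W$.

**Theorem 1.1.** *Assume A1–2. Let $\Lambda(1;E)\le1$, and let $|E_N-E|\le N^{-\alpha}$ for some $\alpha\in(0,1)$. Then:*

*(i) $\xi_N$ converges in distribution to the Poisson process of constant intensity $\varrho(E)$.*

*(ii) For every $T<\infty$,*
$$\lim_{R\to\infty}\limsup_{N\to\infty}\ \mathbb E\sum_{k:\,|\lambda_k-E_N|\le T/N}\ \sum_{d(x,y)>R}|u_k(x)|^2|u_k(y)|^2=0 .$$

Some remarks are in order.

1. The case of interest is $\Lambda(1;E)=1$. There $E_N$ may be the mobility edge itself, or may lie $N^{1-\alpha}$ level spacings inside the extended phase.

2. By (ii), with probability close to one, each eigenfunction in the window has almost all its weight in a ball whose radius does not depend on $N$. In particular $\sum_x|u_k(x)|^4$ is of order one.

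3. The Cauchy component may be arbitrarily small, but the proof needs it, in Lemma 2.3 and in (2.9). Potentials without such a component are not covered, and no rate of convergence is claimed.

4. The method bears some resemblance to the proof by Aizenman and Warzel that absolutely continuous spectrum on trees implies ballistic transport [5]. They turn the recursion for $\operatorname{Im}G$ into a closed, self-improving inequality for its distribution, and deduce where the $\ell^2$-weight of the resolvent lies. They treat the lower tail of $\operatorname{Im}G$ in the extended phase. We treat its upper tail at the critical point, on a graph with loops.

## II. Proof of Poisson statistics at the mobility edge

### A. A Simon–Wolff condition on the scale of the level spacing

Write $z_w=E_N+w/N$. Let $x$ be a uniformly chosen vertex, $\mathbf n$ the indicator function of its neighbors, and $G^{(x)}$ the resolvent with $x$ deleted. Set
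$$\Psi_w=\delta_x+G^{(x)}(z_w)\mathbf n,\qquad \Sigma_w=z_w+\mathbf n\cdot G^{(x)}(z_w)\mathbf n ,$$
where the dot product is bilinear. Neither quantity depends on $V(x)$, and
$$G(x,x;z_w)=\frac1{V(x)-\Sigma_w},\qquad \Sigma_w-\Sigma_{w'}=(z_w-z_{w'})\,\Psi_w\cdot\Psi_{w'} . \tag{2.1}$$
The main step is the following finite-volume analogue of the Simon–Wolff condition [21].

**Theorem 2.1.** *Under the assumptions of Theorem 1.1 there is $M\ge1$ such that, for all $t>0$,*
$$\lim_{R\to\infty}\limsup_{N\to\infty}\ \mathbb P\big(\|\Psi_{iM}1_{d(x,\cdot)>R}\|>t\big)=0 .$$

The mechanism is as follows. The recursion for $\operatorname{Im}G$, together with the triangle inequality, bounds a weighted mean of $\sqrt{\operatorname{Im}G}$ by $\Lambda(1;E)$ times itself, plus a source term. At the critical point this leaves no room for errors. A concave modification of the square root gains a slightly higher moment of $\operatorname{Im}G$, and that gain pays for the loops of the graph when $\operatorname{Im}z=M/N$ with $M$ large. The triangle inequality must then be nearly saturated by the distant parts of the resolvent, which is possible only if those parts vanish.

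Part B deduces Theorem 1.1 from Theorem 2.1. After the preparations of part C, part D deduces Theorem 2.1 from a balance inequality, which is proved in part E.

We use the following standard facts. To place a *probe* at a vertex means to replace its potential by $-i$. With probes on a set $\mathcal P$ and $\eta=\operatorname{Im}z>0$, the Ward identity reads
$$\operatorname{Im}G(y,y)=\eta\|G\delta_y\|^2+\sum_{a\in\mathcal P}|G(a,y)|^2 . \tag{2.2}$$
For probes $a,b$ it gives $|G(a,b)|\le1$, $\eta\|G\delta_a\|^2\le\frac14$, and
$$G(a,a)\in\mathbb D:=\{\gamma:\operatorname{Im}\gamma\ge|\gamma|^2\}.$$
If $a$ is a probe and $y$ is not, averaging over $V(y)$ alone gives
$$\mathbb E_y\big[(1+V(y)^2)|G(a,y)|^2\big]\le\mathbb E_y\big[(1+V(y)^2)\operatorname{Im}G(y,y)\big]\le\pi\sup_v(1+v^2)\rho(v). \tag{2.3}$$
The a priori bound of [3] states that
$$\mathbb E_{y,y'}|G(y,y')|^{1/2}\le C . \tag{2.4}$$
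Both bounds remain valid if further dissipative terms are added to the operator. Finally, by Wegner's estimate [24], an interval $I$ contains on average at most $CN|I|$ eigenvalues.

### B. Conditional proof of the main result

We assume Theorem 2.1. We first show that for each fixed $w$ with $\operatorname{Im}w\ge0$,
$$\|\Psi_w-\Psi_{iM}\|\to0\quad\text{in probability.} \tag{2.5}$$
The difference equals $N^{-1}(w-iM)\,G^{(x)}(z_w)\Psi_{iM}$, and $N^{-1}\|G^{(x)}(z_w)\|$ is tight by Wegner's estimate. By Theorem 2.1 we may therefore replace $\Psi_{iM}$ by its restriction to a ball of fixed radius, where its entries are tight by (2.4). For $y$ in that ball,
$$\|G^{(x)}(z_w)\delta_y\|\le\big(1+|z_w-z_{iM}|\,\|G^{(x)}(z_w)\|\big)\,\|G^{(x)}(z_{iM})\delta_y\| .$$
The last norm has second moment $O(N)$ by (2.2) and (2.3). This proves (2.5). It also follows that $\|\Psi_w\|$ is tight.

The spectrum is almost surely simple. By (2.1), a real number $z_t$ is an eigenvalue when $V(x)=\Sigma_t$, with eigenfunction $\Psi_t/\|\Psi_t\|$, and $d\Sigma_t/dz_t=\|\Psi_t\|^2$. A change of variables gives the spectral averaging formula
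$$N\,\mathbb E\sum_k|u_k(x)|^2\,\Phi(\lambda_k,H)=\int\mathbb E\Big[\rho(\Sigma_t)\,\Phi(z_t,H)\big|_{V(x)=\Sigma_t}\Big]dt \tag{2.6}$$
for $\Phi\ge0$, which may also depend on $x$. The expectation in (ii) thus equals
$$\int_{-T}^T\mathbb E\Big[\rho(\Sigma_t)\,\frac{\|\Psi_t1_{d(x,\cdot)>R}\|^2}{\|\Psi_t\|^2}\Big]dt .$$
Since $\|\Psi_t\|\ge1$, assertion (ii) follows from (2.5), Theorem 2.1 and dominated convergence.

For (i) we use the Palm characterization of the Poisson process. Let $f(t)=\sum_jb_j\operatorname{Im}(t-w_j)^{-1}$ be a finite sum with $b_j\ge0$ and $\operatorname{Im}w_j>0$. Let $\xi_N^{(x)}$ be the point process with $x$ deleted. By Cramer's rule and (2.1),
$$\frac1N\big(\operatorname{tr}G-\operatorname{tr}G^{(x)}\big)(z_w)=\frac{\Psi_w\cdot\Psi_w}{N(V(x)-\Sigma_w)} .$$
This tends to zero in probability, because $\|\Psi_w\|$ and $G(x,x;z_w)$ are tight. At $V(x)=\Sigma_t$ it equals $(t-w)^{-1}\,\Psi_w\cdot\Psi_w/(\Psi_t\cdot\Psi_w)$, which tends to $(t-w)^{-1}$ by (2.5). Hence, in probability,
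$$\xi_N(f)-\xi_N^{(x)}(f)\to0, \tag{2.7}$$
$$\xi_N(f)\big|_{V(x)=\Sigma_t}-\xi_N^{(x)}(f)\to f(t). \tag{2.8}$$

Put $\mathcal L_N(s)=\mathbb Ee^{-s\xi_N(f)}$ for $s\in[0,1]$. We claim that
$$\mathbb E\big[\rho(\Sigma_t)e^{-s\xi_N^{(x)}(f)}\big]=\varrho(E)\mathcal L_N(s)+o(1). \tag{2.9}$$
Fix $n$. Applying (2.7) one site at a time, we may replace $\xi_N^{(x)}(f)$ by the value of $\xi_N(f)$ for a potential resampled in the ball of radius $n$ around $x$. The original potentials in that ball then enter only through
$$\rho(\Sigma_t)=\pi^{-1}\mathbb E_{W(x)}\operatorname{Im}(W(x)-i\beta-\Sigma_t)^{-1}.$$
This expression is bounded and harmonic in each $V(y)$ in the lower half-plane. Averaging over the Cauchy parts therefore replaces $V$ by $W-i\beta$ throughout the ball [15].

The resulting resolvent, restricted to the ball, has norm at most $1/\beta$. By the resolvent identity and the Combes–Thomas estimate [11], its $(x,x)$ entry differs by $O(e^{-cn})$ from that of the isolated ball of radius $n-1$, whatever the exterior. The ball is a tree with probability tending to one. Letting $N\to\infty$ and then $n\to\infty$ proves (2.9).

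Now (2.6), (2.8) and (2.9) give
$$-\mathcal L_N'(s)=\varrho(E)\,\mathcal L_N(s)\int fe^{-sf}dt+o(1),$$
with a uniformly bounded error. Hence $\mathcal L_N(1)\to\exp(-\varrho(E)\int(1-e^{-f})dt)$.

The integrals of finitely many Poisson kernels against $\xi_N$ thus converge jointly to those of the Poisson process. These kernels span a dense subspace of $L^1(\mathbb R)$, and $\mathbb E|\xi_N(g)|\le C\|g\|_1$ by Wegner's estimate. This proves (i). ∎

### C. Opening the graph around an edge

From now on $z=z_{iM}$ and $\eta=M/N$. We work with the configuration model, in which $K+1$ half-edges at each vertex are matched uniformly. It is simple with probability bounded away from zero, and conditioned on that event it is $\mathcal G_N$ [10]. It therefore suffices to prove Theorem 2.1 for this model.

Let $F>0$ be the principal eigenfunction of $T_1$. We identify the closed upper half-plane with $\mathbb D$ by $\gamma=-(\sigma+i)^{-1}$. Put $\varphi(\gamma)=|\sigma+i|F(\sigma)$ on $\partial\mathbb D$, and extend $\log\varphi$ harmonically. By Lemma A.1, $\varphi$ is Hölder continuous on $\mathbb D$, and we may normalize it so that $c\le\varphi\le1$.

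For a directed edge $e=(x,x_-)$, let $H_e$ be obtained by deleting $e$ and placing probes at both of its ends. Let $d_e$ be the distance in the graph without $e$. Define
$$\psi_e=(H_e-z)^{-1}\delta_x,\qquad\gamma_e=\psi_e(x),\qquad X_e^R=\sqrt\eta\,\varphi(\gamma_e)\,\|\psi_e1_{d_e(x,\cdot)\ge R}\|\le1 .$$
We choose $e$ uniformly. For a small $\kappa>0$, to be fixed in part E, put
$$p=1+\kappa,\qquad S=\eta^{p/2}\big(1+\mathbb E\|\psi_e\|^p\big).$$

Regard $x_-$ as the parent of $x$, and label the children of a vertex by the cyclic order of its half-edges. For a descendant $v$ with a given sequence of labels, the edge $(v,v_-)$ to its parent is again uniform. We abbreviate that edge by $v$ in subscripts.

**The open system.** Fix a subtree of descendants of $x$, of depth $n\ge1$, in which each vertex has $K$ children or none. Write $m=K^n$. Let $B$ consist of this subtree and $x_-$. Take an independent uniform edge $e'=(x',x'_-)$ and put $B^+=B\cup\{x',x'_-\}$. The *ports* are the leaves of the subtree together with $x_-$, $x'$ and $x'_-$.

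Let $H^\circ$ be obtained by deleting the explored edges, including $e$ and $e'$, and placing probes on all of $B^+$. Let $G^\circ$ be its resolvent at $z$, let $d^\circ$ be the distance in its graph, and put $\psi_a^\circ=G^\circ\delta_a$.

Let $\Omega$ be the event that the explored vertices are distinct and that $d^\circ(a,b)>R$ for distinct ports. Then $\mathbb P(\Omega^c)\le C_Rm^2/N$. Each port retains exactly $K$ half-edges, and the unexplored half-edges are matched uniformly. Consequently, *on $\Omega$ the law of $H^\circ$ is invariant under permutations of the ports.*

Write $\mathbb E^\circ$ for the average over the potentials on $B^+$. The operator $H^\circ$ does not depend on them.

**The tree approximation.** For an explored directed edge $f$ starting at $x_f$, the operator $Q=H_f-H^\circ$ is supported on $B^+$. Hence
$$\psi_f=\sum_{a\in B^+}c^f_a\psi_a^\circ,\qquad c^f=\delta_{x_f}-Q\psi_f=(1+QG^\circ)^{-1}\delta_{x_f}. \tag{2.10}$$
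Let $D$ be the diagonal part of $G^\circ$ on $B^+$, and put
$$\tilde c^f=(1+QD)^{-1}\delta_{x_f},\qquad \tilde\psi_f=D\tilde c^f,\qquad \tilde\gamma_f=\tilde\psi_f(x_f).$$
We omit the superscript when $f=e$. Explicitly, give each leaf $a$ the self-energy $\sigma_a$ defined by $G^\circ(a,a)=-(\sigma_a+i)^{-1}$. Then
$$\Gamma_u=\frac1{V(u)-\sigma_u},\quad \sigma_u=z+\sum_{y\text{ child of }u}\Gamma_y,\quad \tilde\psi_e(x)=\frac{-1}{\sigma_x+i},\quad\tilde\psi_e(u)=\Gamma_u\tilde\psi_e(u_-), \tag{2.11}$$
where the second relation applies to vertices that are not leaves.

For a leaf $v$ we have $\tilde c^{\,v}=\delta_v$ and $\tilde\gamma_v=G^\circ(v,v)$. Likewise $\tilde c^{\,e'}=\delta_{x'}$. Set
$$X_v^\circ=\sqrt\eta\,\varphi(\tilde\gamma_v)\|\psi_v^\circ1_{d^\circ(v,\cdot)\ge R}\|,\qquad A_v=\frac{\varphi(\gamma_e)|c_v|}{\varphi(\gamma_v)},\qquad\tilde A_v=\frac{\varphi(\tilde\gamma_e)|\tilde c_v|}{\varphi(\tilde\gamma_v)} .$$
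Since $c_v=\psi_e(v_-)-(V(v)+i)\psi_e(v)$, the multiplier $A_v$ is the same for all subtrees having $v$ as a leaf.

The next lemma bounds the effect of loops by $S$. The use of a Ward identity at a resampled edge follows [8].

**Lemma 2.2.** *There are $r\in(0,\frac18]$ and $C,C_0\ge2$, independent of $\kappa\in(0,r]$, $M\ge1$, $R$ and the subtree, with the following property. On $\Omega$ there is a random variable $\Delta\ge0$ with*
$$\mathbb E[\Delta+\Delta^{1-r};\Omega]\le Cm^{C_0}M^{-r/2}S \tag{2.12}$$
*such that, for every leaf $v$,*
$$\|\psi_v-\psi_v^\circ\|+\|\psi_{e'}-\psi_{x'}^\circ\|+\Big\|\varphi(\gamma_e)\psi_e-\varphi(\tilde\gamma_e)\sum_a\tilde c_a\psi_a^\circ\Big\|\le\frac\Delta{\sqrt\eta}, \tag{2.13}$$
$$|X_v^R-X_v^\circ|+X_v^\circ|A_v-\tilde A_v|\le\Delta . \tag{2.14}$$
*Moreover, $\mathbb E[\tilde A_v^2(X_v^\circ)^p;\Omega]\le Cm^{C_0}S$. If $S\to0$ and the subtree is fixed, then $\psi_e-\tilde\psi_e\to0$ on $B$ in probability.*

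*Proof.* Put
$$X_*=\sqrt\eta\sum_{a\in B^+}\|\psi_a^\circ\|,\qquad\varepsilon=\sum_{a\ne b\in B^+}|G^\circ(a,b)| .$$
Both are at most $Cm^2$. We first prove that
$$\mathbb E[X_*^p;\Omega]\le Cm^CS,\qquad\mathbb E[\varepsilon^p;\Omega]\le Cm^CM^{-p/2}S. \tag{2.15}$$

Let $\mathcal E=\sum_{d(x,y)\le n+1}|\psi_{e'}(y)|$. Apply (2.10) with $f=e'$, and use the equation for $\psi_{e'}$ to express $V(a)\psi_{e'}(a)$ through the values at $a$ and its neighbors. This gives
$$\psi^\circ_{x'}=\psi_{e'}-\sum_{a\in B}c_a^{e'}\psi_a^\circ,\qquad\sum_{a\in B}|c^{e'}_a|\le C\mathcal E .$$
By (2.2) it follows that $|G^\circ(a,x')|\le C\mathcal E$ for $a\in B$, and that $\sqrt\eta\|\psi^\circ_{x'}\|\le\sqrt\eta\|\psi_{e'}\|+C\mathcal E$.

Given the graph, the potential and $e'$, the vertex $x$ is uniform. The conditional mean of $\mathcal E^2$ is therefore at most
$$Cm^2N^{-1}\|\psi_{e'}\|^2=Cm^2M^{-1}\eta\|\psi_{e'}\|^2 . \tag{2.16}$$
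Jensen's inequality yields $\mathbb E\mathcal E^p\le Cm^pM^{-p/2}S$. Permutation invariance extends these bounds to all ports and pairs of ports. The other vertices of $B^+$ are isolated in $H^\circ$. This proves (2.15).

Next, summing over the explored directed edges, put
$$Z=1+\sum_f(\|c^f\|+\|\tilde c^f\|),\qquad\tau=1+\sum_f\|(1+QD)^{-1}Q\| .$$
By (2.3) and (2.10), $\mathbb E^\circ Z^2\le Cm^C$. Also
$$(1+QD)^{-1}Q=Q-Q(Q+D^{-1})^{-1}Q,$$
and (2.4) applies to the dissipative resolvent $(Q+D^{-1})^{-1}$. Since $\mathbb E|V|^{1/2}<\infty$, Hölder's inequality gives $\mathbb E^\circ\tau^{1/6}\le Cm^C$, and then $\mathbb E^\circ(\tau Z)^{1/7}\le Cm^C$.

The identity $c^f-\tilde c^f=-(1+QD)^{-1}Q(G^\circ-D)c^f$ shows that
$$\|c^f-\tilde c^f\|\le\tau Z\varepsilon,\qquad\|(\psi_f-\tilde\psi_f)1_{B^+}\|\le2\tau Z\varepsilon . \tag{2.17}$$
Let $q\le\frac17$ be a Hölder exponent of $\varphi$, and let $\omega=\min(1,\tau Z\varepsilon)^q$. Then
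$$\|c^f-\tilde c^f\|\le\omega Z,\qquad|\varphi(\gamma_f)-\varphi(\tilde\gamma_f)|\le C\omega .$$
Thus (2.13) and (2.14) hold with $\Delta=C\omega ZX_*$.

Since $\omega^2\le\omega$, the Cauchy–Schwarz inequality gives $\mathbb E^\circ[\omega Z]\le Cm^C\varepsilon^{q/2}$. Take $r=q/8$, so that $q(1-r)/2\ge r+\kappa$. Then
$$\mathbb E^\circ[\Delta+\Delta^{1-r}]\le Cm^CX_*^{1-r}\varepsilon^{r+\kappa}.$$
The two exponents add up to $p$, so (2.12) follows from (2.15) by Hölder's inequality. The last two assertions follow from (2.15), (2.17) and the moment bounds on $Z$ and $\tau$. ∎

We have no information on the self-energies of the leaves. The Cauchy component makes it unnecessary. Put $\theta=K/(K+\beta^2)<1$.

**Lemma 2.3.** *Let $\Phi\ge0$ be subharmonic in $\mathbb C^+$ and continuous on its closure in the Riemann sphere. Suppose that all leaves below $u$ lie $j\ge1$ generations below it. Then, for arbitrary self-energies of these leaves,*
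$$\mathbb E^\circ\Phi(\Gamma_u)\le\big(1+C\theta^j+C|z-E|\big)\int\Phi\,d\nu_E .$$
*The same bound holds for $z$ plus the sum of $K-1$ such variables from disjoint branches, with the law of $\zeta$ in place of $\nu_E$.*

*Proof.* Bound $\Phi$ by its Poisson integral. As in part B, the Cauchy average then substitutes $W-i\beta$ for $V$ in (2.11). Call the resulting values $\Gamma'$, and compare them with the values $\Gamma''=\Gamma^W(z+i\beta)$ of the infinite branches.

Above the leaves, both lie in a fixed compact subset of $\mathbb C^+$ and obey the same recursion. Moreover,
$$|\Gamma'_u|^2\sum_{y\text{ child of }u}\operatorname{Im}\Gamma'_y\le\theta\operatorname{Im}\Gamma'_u ,$$
because the sum is at most $K/\beta$, and likewise for $\Gamma''$. By Cauchy–Schwarz, the ratio $|\Gamma'-\Gamma''|/(\operatorname{Im}\Gamma'\operatorname{Im}\Gamma'')^{1/2}$ at a vertex is at most $\theta$ times its maximum over the children. Hence
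$$|\Gamma'_u-\Gamma^W_u(E+i\beta)|\le C\theta^j+C|z-E| .$$
Apply Harnack's inequality and average over $W$. The proof for sums is the same. ∎

### D. The utility of a balance inequality

For $\delta\in(0,\frac12]$ let
$$h(X)=\frac X{1+\delta X^\kappa}.$$
This function is increasing, subadditive and $1$-Lipschitz. For $\kappa\le\frac12$, the function $t\mapsto h(e^t)$ is convex.

Take as subtree the full tree of some depth $n_0$, and let $\Pi$ be the indicator of $\{d_e(x,\cdot)\ge R+n_0\}$. For the $K^{n_0}$ leaves define
$$\mathbf a_v=\sqrt\eta\,\varphi(\tilde\gamma_e)\,\tilde c_v\,\Pi\psi_v^\circ,\qquad\Theta_R=\sum_vh(\|\mathbf a_v\|)-h\Big(\Big\|\sum_v\mathbf a_v\Big\|\Big)\ge0 .$$
Thus $\Theta_R$ measures the loss in the triangle inequality.

**Theorem 2.4.** *There are $\kappa,\delta,n_0,M$ and $c>0$ such that, for every $R\ge0$ and all large $N$,*
$$\mathbb Eh(X_e^{R+n_0})+\mathbb E[\Theta_R;\Omega]+cS\le\mathbb Eh(X_e^R)+C_R\,\eta^{p/2}. \tag{2.18}$$

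*Proof of Theorem 2.1, assuming Theorem 2.4.* There are four steps.

**Step 1: the losses are small.** Sum (2.18) over $R=0,n_0,\dots,(k-1)n_0$. Since $h$ is $1$-Lipschitz,
$$\sum_{j<k}\mathbb E[\Theta_{jn_0};\Omega]+ckS\le\sqrt\eta\;\mathbb E\|\psi_e1_{d_e(x,\cdot)<kn_0}\|+o(\sqrt\eta). \tag{2.19}$$
For $k=1$, this and (2.3) show that $S\to0$.

Let $U(R)$ be the mean norm of the function (2.11) on the generations $0,\dots,R-1$, when $z$ is replaced by $E$ and the $\Gamma_u$ in generation $R$ are independent with law $\nu_E$. We claim that
$$\limsup_{N\to\infty}\mathbb E\|\psi_e1_{d_e(x,\cdot)<R}\|\le U(R).$$
All the norms involved are bounded in $L^2$ by (2.3). By Lemma 2.2, applied to the full tree of a large fixed depth $n$, we may replace $\psi_e$ by $\tilde\psi_e$. The norm is then a bounded subharmonic function of each $\Gamma_u$ in generation $R$. Apply Lemma 2.3 to each of these variables, and let $N\to\infty$ and then $n\to\infty$. This proves the claim.

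Lemma A.3 states that $U(R)=o(R)$. Dividing (2.19) by $k\sqrt\eta$, we obtain
$$S=o(\sqrt\eta),\qquad\lim_{k\to\infty}\limsup_{N\to\infty}\frac1{k\sqrt\eta}\sum_{j<k}\mathbb E[\Theta_{jn_0};\Omega]=0 . \tag{2.20}$$

**Step 2: distant weight would occur at two siblings at once.** Put $Y_f^R=\|\psi_f1_{d(x_f,\cdot)>R}\|$. We shall show that
$$\lim_{R\to\infty}\limsup_{N\to\infty}\mathbb P(Y_e^R>t)=0\qquad\text{for all }t>0 . \tag{2.21}$$
Suppose this fails. By monotonicity in $R$, there are then $t>0$ and a subsequence along which $\mathbb P(Y_e^R>2t)\ge t$ holds eventually, for each $R$.

Fix $R$, put $R'=R+2n_0+1$, and let $v$ be a leaf. Given the graph and the potential, the edges $(v,v_-)$ and $e'$ are independent and uniform. By Jensen's inequality,
$$\mathbb P\big(Y_v^{R'}>2t,\ Y_{e'}^{R'}>2t\big)\ge t^2 .$$
For a port $a$ put $y_a=\|\psi_a^\circ1_{d(B^+,\cdot)>R}\|$. By (2.12) and (2.20), $\Delta/\sqrt\eta\to0$ in probability. As in (2.16), the norm of $\psi_v$ on any fixed ball around $x'$ tends to zero in probability, and so does that of $\psi_{e'}$ on any fixed ball around $x$. Hence (2.13) gives
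$$\mathbb P(y_v>t,\ y_{x'}>t)\ge t^2-o(1).$$
We may exchange $x'$ with a sibling $v'$ of $v$. Since $\|\Pi\psi_a^\circ\|\ge y_a$ for every leaf $a$,
$$\mathbb P\big(\|\Pi\psi_v^\circ\|>t,\ \|\Pi\psi_{v'}^\circ\|>t\big)\ge t^2-o(1). \tag{2.22}$$

**Step 3: the two contributions need not be aligned.** All constants in this step are independent of $R$. By (2.11),
$$\tilde c_v=\tilde\psi_e(v_-)\,\frac{\sigma_v+i}{\sigma_v-V(v)},$$
and the first factor is common to $v$ and $v'$.

The self-energies are tight by (2.4). We can thus choose $L\ge1$ so that the event in (2.22), together with $|\sigma_v|,|\sigma_{v'}|,|V(v')|\le L$, has probability at least $t^2/2$. This event does not involve $V(v)$.

On the two intervals $V(v)\in\pm[10L,11L]$, the argument of $\sigma_v-V(v)$ is within $0.11$ of $\pi$ and of $0$, respectively. On at least one of them, the angle between $\mathbf a_v$ and $\mathbf a_{v'}$, regarded as real vectors, is therefore at least $\pi/3$. Both intervals have positive probability.

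By (2.11), the numbers $1/|\tilde\psi_e(v_-)|$ and $|\tilde c_a|$ are tight. So, with probability bounded away from zero,
$$\sum_v\|\mathbf a_v\|\le C,\qquad\sum_v\|\mathbf a_v\|-\Big\|\sum_v\mathbf a_v\Big\|\ge c\sqrt\eta .$$
The function $h$ is subadditive, and $h'$ is bounded below on $[0,C]$. Hence $\mathbb E[\Theta_R;\Omega]\ge c\sqrt\eta$ eventually along the subsequence, for every $R$. This contradicts (2.20) and proves (2.21).

**Step 4: closing the edge.** Let $\bar e$ be the reversal of $e$. The vector $(H_e-z)\Psi_{iM}$ is supported on $\{x,x_-\}$, and its two entries are tight by (2.4). So $\Psi_{iM}$ is a linear combination of $\psi_e$ and $\psi_{\bar e}$ with tight coefficients. Theorem 2.1 now follows from (2.21). ∎

### E. Derivation of the balance inequality

Put $C_1=\log K/|\log\theta|$, and fix $\kappa\in(0,\alpha]$ with
$$\kappa(1+C_0C_1)\le r/2 . \tag{2.23}$$
Take $n_0$ and $\delta$ from Lemma A.2. Below, the constants $C$ may depend on these choices, but not on $R$, $M$, $N$ or the cutoff $L\ge1$. The constants $C_R$ may depend on everything except $N$.

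**Lemma 2.5.** *Suppose that $v$ is a leaf of depth $n_0$ and that all other leaves have depth $n>n_0$. Then, for arbitrary self-energies of the leaves and all $X\in[0,1]$,*
$$K^{n_0}\,\mathbb E^\circ h(\tilde A_vX)\le h(X)-\delta X^p+C_2\big(\theta^n+|z-E|\big)X . \tag{2.24}$$

*Proof.* For each of the $n_0$ vertices $u$ on the path from $x$ to $v_-$, let $\zeta_u$ be $z$ plus the sum of $\Gamma_y$ over the children $y$ of $u$ off the path to $v$. These variables are independent under $\mathbb E^\circ$, and independent of the potentials on the path.

A dissipative operator on a path with a probe at one end is invertible, since a null vector must vanish at the probe and hence everywhere. Thus $\tilde\gamma_e$ and $\tilde c_v$ are bounded fractional linear functions of each $\zeta_u$ in the closed upper half-plane. Since $\log\varphi$ is harmonic and $h(e^t)$ is convex and increasing, $h(\tilde A_vX)$ is subharmonic in each $\zeta_u$.

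By Lemma 2.3 we may replace the $\zeta_u$, one at a time, by independent copies of $\zeta$. This costs a factor $1+C(\theta^n+|z-E|)$. It turns $\tilde A_v$ into the multiplier $A^{(n_0)}$ of Appendix A, started at $\sigma_v$, and Lemma A.2 gives (2.24). ∎

The error in (2.24) decreases with the depth $n$, while the error in Lemma 2.2 increases. We reconcile the two by choosing $n$ according to the size of $X$.

*Proof of Theorem 2.4.*

**Step 1: the triangle inequality.** Use the full tree of depth $n_0$. The coefficients $\tilde c_a$ vanish at $x_-$, $x'$ and $x'_-$, and $\Pi\psi_a^\circ=0$ at interior vertices. Also $\|\mathbf a_v\|\le\tilde A_vX_v^\circ$. By (2.13), on $\Omega$,
$$h(X_e^{R+n_0})+\Theta_R\le\sum_vh(\tilde A_vX_v^\circ)+\Delta . \tag{2.25}$$

**Step 2: decomposition into scales.** Let $(\chi_l)_{l\ge0}$ be a partition of unity on $(0,1]$, where $\chi_l$ is supported in $[2^{-l-1},2^{-l+1}]$ and has Lipschitz constant $C2^l$. Define
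$$h_l(A,X)=\chi_l(X)\,h\big(\min(AX,LX^{1-\kappa})\big).$$
If $AX>LX^{1-\kappa}$, then $AX\le A^2X^p/L$. Hence
$$h(AX)\le\sum_lh_l(A,X)+A^2X^p/L .$$
The function $h_l$ is bounded by $CL2^{-l(1-\kappa)}$. It is Lipschitz in $X$ with constant $CL2^{l\kappa}$, and in $A$ with constant $X$. For any subtree having $v$ as a leaf, (2.14) therefore gives
$$|h_l(A_v,X_v^R)-h_l(\tilde A_v,X_v^\circ)|\le CL2^{l\kappa}\min(2^{-l},\Delta)\le CL2^{-l(r-\kappa)}\Delta^{1-r}. \tag{2.26}$$
Insert these bounds into (2.25) and apply Lemma 2.2:
$$\mathbb Eh(X_e^{R+n_0})+\mathbb E[\Theta_R;\Omega]\le\sum_v\sum_l\mathbb Eh_l(A_v,X_v^R)+C\big(L^{-1}+LM^{-r/2}\big)S+\frac{C_R}N . \tag{2.27}$$
The double sum no longer refers to any particular open system.

**Step 3: a separate opening for each scale.** Let $n_l$ be the least $n>n_0$ with $C_2\theta^n\le\frac\delta2\,2^{-(l+1)\kappa}$. Then
$$m_l:=K^{n_l}\le C2^{l\kappa C_1}.$$
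For given $v$ and $l$, use the subtree of Lemma 2.5 with $n=n_l$. Since $X_v^\circ$ does not depend on the potentials on $B^+$, (2.24) gives
$$K^{n_0}\,\mathbb E^\circ h_l(\tilde A_v,X_v^\circ)\le g_l(X_v^\circ),\qquad g_l(X):=\chi_l(X)\Big(h(X)-\frac\delta2X^p+C_2|z-E|X\Big).$$
The function $g_l$ is nonnegative, bounded by $C2^{-l}$, and Lipschitz with constant $C$. So $|g_l(X_v^\circ)-g_l(X_v^R)|$ also obeys the bound in (2.26). As $X_v^R$ has the law of $X_e^R$, we obtain
$$K^{n_0}\mathbb Eh_l(A_v,X_v^R)\le\mathbb Eg_l(X_e^R)+CL2^{-l(r-\kappa)}m_l^{C_0}M^{-r/2}S+C_R2^{-l(1-\kappa)}\frac{m_l^2}N .$$
The last term accounts for $\Omega^c$. By (2.23), both error terms are summable in $l$.

**Step 4: absorbing the errors.** Summing over $v$ and $l$, the left side of (2.27) is at most
$$\mathbb Eh(X_e^R)-\frac\delta2\mathbb E(X_e^R)^p+C_2|z-E|\,\mathbb EX_e^R+C\big(L^{-1}+LM^{-r/2}\big)S+\frac{C_R}N .$$
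By (2.3), the norm of $\psi_e$ on a ball of radius $R$ has second moment at most $C_R$. Hence
$$\mathbb E(X_e^R)^p\ge c_1S-C_R\eta^{p/2},$$
with $c_1>0$ independent of $R$ and $M$. Furthermore $\mathbb EX_e^R\le\eta^{-\kappa/2}S$, and $|z-E|\,\eta^{-\kappa/2}\to0$ because $\kappa\le\alpha$.

Choose first $L$ and then $M$ so large that $C(L^{-1}+LM^{-r/2})\le c_1\delta/8$. Then (2.18) holds with $c=c_1\delta/4$. ∎

Together with the three lemmas of Appendix A, this completes the proof of Theorem 1.1.

## Appendix A: On the transfer operator

We suppress $E$ and write $\langle\sigma\rangle=(1+\sigma^2)^{1/2}$. The reflection symmetry in the first lemma goes back to [1].

**Lemma A.1.** *For $0<s<2$, $T_s$ has a simple principal eigenvalue $\Lambda(s)$. Its eigenfunction $F_s$ can be chosen so that $\langle\sigma\rangle^sF_s$ is strictly positive and Hölder continuous on $\mathbb R\cup\{\infty\}$. The function $\log\Lambda$ is analytic and convex, and $\Lambda(s)=\Lambda(2-s)$. If $\Lambda(1)=1$, then $\Lambda(s)>1$ for $s\ne1$.*

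*Proof.* The laws of $V$ and $\zeta$ are mixtures of Cauchy laws with parameters in a compact subset of $\mathbb C^+$. Put $\Phi(y)=\mathbb EF(y+\zeta)$ and $(J_s\Phi)(y)=|y|^{-s}\Phi(1/y)$, so that
$$T_sF(\sigma)=K\,\mathbb E(J_s\Phi)(V-\sigma).$$
If $|F|\le\langle\cdot\rangle^{-s}$, then $|\Phi|+|\Phi'|\le C\langle\cdot\rangle^{-s}$. Hence
$$J_s\Phi(y)=\Phi(0)\langle y\rangle^{-s}+O(\langle y\rangle^{-s-1}).$$
Convolving with $\rho$, we find that $\langle\sigma\rangle^sT_sF$ is bounded, has a bounded derivative, and equals $K\Phi(0)+O(\langle\sigma\rangle^{-c})$. It is thus uniformly Hölder continuous on $\mathbb R\cup\{\infty\}$. It is strictly positive if $F\ge0$ and $F\neq0$. So $T_s$ is compact and strongly positive, and the Krein–Rutman theorem applies.

Analyticity follows from perturbation theory for the simple eigenvalue of the family $\langle\cdot\rangle^sT_s\langle\cdot\rangle^{-s}$. Convexity follows from Hölder's inequality applied to its powers.

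Put $\Phi_s(y)=\mathbb EF_s(y+\zeta)$ and $(Pg)(y)=\mathbb Eg(V-\zeta-y)$. The operator $P$ has a symmetric kernel, and $KPJ_s\Phi_s=\Lambda(s)\Phi_s$. Integrating against $J_{2-s}\Phi_{2-s}$ gives
$$\Lambda(s)\int\Phi_s\,J_{2-s}\Phi_{2-s}=\Lambda(2-s)\int\Phi_{2-s}\,J_s\Phi_s .$$
The two integrals are finite and positive, and the substitution $y\mapsto1/y$ shows that they are equal.

So $\Lambda$ is minimal at $s=1$. For $\sigma'=\zeta+(V-\sigma)^{-1}$ we have
$$|V-\sigma|\,\langle\sigma'\rangle/\langle\sigma\rangle\le C\langle V\rangle\langle\zeta\rangle ,$$
and Jensen's inequality gives $\Lambda(s)\ge Ke^{-Cs}$. If $\Lambda(1)=1$, the function $\Lambda$ is therefore not constant. By analyticity and convexity its minimum is strict. ∎

Extend $F=F_1$ to the upper half-plane by $F(\sigma)=\varphi(\gamma)/|\sigma+i|$. For independent copies $(V_j,\zeta_j)$ of $(V,\zeta)$ and an initial value $\sigma_0$, define
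$$\sigma_j=\zeta_j+\frac1{V_j-\sigma_{j-1}},\qquad A_j=\frac{F(\sigma_j)}{|V_j-\sigma_{j-1}|\,F(\sigma_{j-1})},\qquad A^{(n)}=A_1\cdots A_n .$$
As a function of $\gamma_0=-(\sigma_0+i)^{-1}$, $\log A^{(n)}$ is continuous on $\mathbb D$ and harmonic in its interior. Since $F^s\asymp F_s$, on $\partial\mathbb D$ we have
$$K^n\mathbb EA^{(n)}=\Lambda(1)^n,\qquad K^n\mathbb E(A^{(n)})^s\asymp\Lambda(s)^n . \tag{A.1}$$

**Lemma A.2.** *Let $\Lambda(1)\le1$, $\kappa\in(0,\frac12]$ and $p=1+\kappa$. There are $n_0\ge1$ and $\delta\in(0,\frac12]$ such that, for all $\gamma_0\in\mathbb D$ and $X\in[0,1]$,*
$$K^{n_0}\mathbb Eh(A^{(n_0)}X)\le h(X)-\delta X^p .$$

*Proof.* Since $h(X)\ge X-\delta X^p$, it suffices to bound the left side by $X-2\delta X^p$. By subharmonicity, $K^n\mathbb EA^{(n)}\le\Lambda(1)^n$ on all of $\mathbb D$. This settles the case $\Lambda(1)<1$.

Let $\Lambda(1)=1$. By (A.1) and Lemma A.1, we can choose $n_0$ so that $A=A^{(n_0)}$ satisfies $K^{n_0}\mathbb EA^p>4$ on $\partial\mathbb D$. By compactness there is $L_0$ such that
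$$K^{n_0}\mathbb E\min(A,L_0)^p\ge4$$
in a neighborhood of $\partial\mathbb D$. If $\delta L_0^\kappa\le1$, then
$$h(AX)\le AX-\tfrac\delta2\min(A,L_0)^pX^p ,$$
which proves the bound in that neighborhood.

In the interior of $\mathbb D$, $A$ is strictly smaller than its Poisson integral unless it is constant. The map $\sigma_0\mapsto\sigma_{n_0}$ is an automorphism of $\mathbb C^+$, and $A=f(\sigma_{n_0})/f(\sigma_0)$ for the bounded function $f(\sigma)=F(\sigma)\sqrt{\operatorname{Im}\sigma}$. Comparing suprema shows that a constant $A$ must equal $1$. By (A.1), this cannot happen almost surely.

The function $K^{n_0}\mathbb EA$ is thus less than $1$ in the interior, where it is continuous by dominated convergence. It is at most $1-c$ on the remaining compact set, and there it suffices to take $2\delta\le c$. ∎

The last lemma concerns what is called the boundary case of a branching random walk [9]. Its proof uses the change of measure of [16] and an argument in the spirit of [13].

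**Lemma A.3.** *If $\Lambda(1)\le1$, then $U(R)=o(R)$.*

*Proof.* Let $\psi$ be the function whose mean norm is $U(R)$. For a vertex $v$ in generation $k<R$, the self-energies from $v$ up to the root form the chain $\sigma_0,\dots,\sigma_k$. The law of $\sigma_0$ is absolutely continuous and does not depend on $k$ or $R$. At the $j$-th ancestor of $v$ we have $|\psi|\asymp F(\sigma_j)A_{j+1}\cdots A_k$. Put
$$D_k=\sum_{j=0}^kF(\sigma_j)^2(A^{(j)})^{-2}.$$
Writing $\|\psi\|=\sum_v|\psi(v)|^2/\|\psi\|$, we get
$$U(R)\le C\sum_{k<R}K^k\,\mathbb E\big[A^{(k)}\min(1,D_k^{-1/2})\big].$$
If $\Lambda(1)<1$, this sum is bounded.

If $\Lambda(1)=1$, weight each step of the chain by $KA_j$. This defines a Markov chain with a positive transition density. By Lemma A.1 it has an ergodic stationary law, equivalent to Lebesgue measure. By bounded convergence, it suffices to show that $D_\infty=\infty$ almost surely for the stationary chain.

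Under that law $\log A_1$ is integrable. First-order perturbation theory identifies its mean as $\Lambda'(1)$, which is zero by symmetry. With $\vartheta$ the shift,
$$D_\infty=F(\sigma_0)^2+A_1^{-2}\,D_\infty\circ\vartheta ,$$
so the event $\{D_\infty<\infty\}$ has probability zero or one. In the second case,
$$\log D_\infty-\log D_\infty\circ\vartheta>-2\log A_1 .$$
The left side is a coboundary with an integrable lower bound, so it has mean zero by the ergodic theorem. The mean of $\log A_1$ would then be positive, a contradiction. ∎

## Appendix B: The (known) location of the transition

This appendix explains the name of the set $\{\Lambda(1;E)=1\}$. It is not used in the proof of Theorem 1.1.

On the rooted tree let
$$\phi(s;E)=\lim_{|x|\to\infty}|x|^{-1}\log\mathbb E|G(0,x;E+i0)|^s ,\qquad\phi(1;E)=\lim_{s\uparrow1}\phi(s;E).$$
For a class of potentials that includes A1–2, the following is shown in [6]. If $\phi(1;E)<-\log K$ almost everywhere on an interval, the spectrum there is pure point. For almost every $E$ with $\phi(1;E)>-\log K$, one has $\operatorname{Im}G(0,0;E+i0)>0$ almost surely. This positivity obeys a zero-one law, and its validity almost everywhere on an interval implies purely absolutely continuous spectrum there.

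The function $|G(0,x)|^s$ is subharmonic in the self-energies of the side branches. Averaging as in Lemma 2.3 gives
$$\phi(s;E)\le\log(\Lambda(s;E)/K)\qquad(0<s<1).$$
So $\Lambda(1;E)<1$ implies localization.

If $G(0,0;E+i0)$ is almost surely real, the same averaging identifies its law as $\nu_E$, and the inequality becomes an equality. For almost every $E$ with $\Lambda(1;E)>1$, this contradicts the second criterion. The spectrum there is therefore absolutely continuous.

Finally, by Harnack's inequality the density of $\zeta$ changes by a factor $1+O(|E-E'|)$ when $E$ is replaced by a nearby $E'$. Hence $\Lambda(1;\cdot)$ is continuous, and it equals one wherever the two phases meet.

## References

1. R. Abou-Chacra, P. W. Anderson, D. J. Thouless, J. Phys. C **6**, 1734 (1973).
2. A. Aggarwal, P. Lopatto, *Mobility edge for the Anderson model on the Bethe lattice*, arXiv:2503.08949.
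3. M. Aizenman, S. Molchanov, Commun. Math. Phys. **157**, 245 (1993).
4. M. Aizenman, S. Warzel, Math. Phys. Anal. Geom. **9**, 291 (2006).
5. M. Aizenman, S. Warzel, *Absolutely continuous spectrum implies ballistic transport for quantum particles in a random potential on tree graphs*, J. Math. Phys. **53**, 095205 (2012).
6. M. Aizenman, S. Warzel, *Resonant delocalization for random Schrödinger operators on tree graphs*, J. Eur. Math. Soc. **15**, 1167 (2013).
7. V. Bapst, J. Math. Phys. **55**, 092101 (2014).
8. R. Bauerschmidt, J. Huang, H.-T. Yau, Commun. Math. Phys. **369**, 523 (2019).
9. J. D. Biggins, A. E. Kyprianou, Electron. J. Probab. **10**, 609 (2005).
10. B. Bollobás, European J. Combin. **1**, 311 (1980).
11. J. M. Combes, L. Thomas, Commun. Math. Phys. **34**, 251 (1973).
12. L. Geisinger, *Poisson eigenvalue statistics for random Schrödinger operators on regular graphs*, Ann. Henri Poincaré **16**, 1779 (2015).
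13. H. Kesten, Proc. Amer. Math. Soc. **49**, 205 (1975).
14. S. Liu, P. Lopatto, *Mobility edge for the Anderson model on random regular graphs*, arXiv:2603.14230.
15. P. Lloyd, J. Phys. C **2**, 1717 (1969).
16. R. Lyons, in *Classical and Modern Branching Processes* (Springer, 1997), p. 217.
17. J. D. Miller, B. Derrida, J. Stat. Phys. **75**, 357 (1994).
18. N. Minami, Commun. Math. Phys. **177**, 709 (1996).
19. A. D. Mirlin, Y. V. Fyodorov, Nucl. Phys. B **366**, 507 (1991).
20. B. I. Shklovskii, B. Shapiro, B. R. Sears, P. Lambrianides, H. B. Shore, Phys. Rev. B **47**, 11487 (1993).
21. B. Simon, T. Wolff, Comm. Pure Appl. Math. **39**, 75 (1986).
22. E. Tarquini, G. Biroli, M. Tarzia, Phys. Rev. B **95**, 094204 (2017).
23. K. S. Tikhonov, A. D. Mirlin, *Statistics of eigenstates near the localization transition on random regular graphs*, Phys. Rev. B **99**, 024202 (2019).
24. F. Wegner, Z. Phys. B **44**, 9 (1981).
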